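\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\ranking}{\textsf{Ranking}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{Ranking on Arbitrary Graphs:\\ Ratio 0.62 via Shifting Ranks along Alternating Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ranking algorithm builds a greedy matching from a uniformly random order of the nodes, without knowing the edges in advance. Chan, Chen, Wu and Zhao proved that its performance ratio on arbitrary graphs is at least $0.523$. The best bound since then is $0.560$, due to Derakhshan and Yu.

We prove ratio $0.62$. The guarantee holds even against the maximum fractional matching, for which Ranking cannot do better than $2/3$. The difficulty on non-bipartite graphs is that inserting a node can make its own neighbor unmatched. We bound this event by a new injection, which shifts ranks cyclically along an alternating path. The analysis ends in three explicit inequalities in one variable and needs no LP solver.
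\end{abstract}

\section{Introduction}

In the \emph{oblivious matching} problem, called the Greedy Matching Game in~\cite{CCWZ}, an algorithm sees the nodes of a graph $G$ but not its edges. It fixes an order in which to probe the pairs of nodes, and it must accept every probed edge whose ends are both unmatched. Its \emph{performance ratio} is the worst case, over all $G$, of the expected size of its matching divided by the size of a maximum matching. Every order achieves $0.5$.

The \ranking\ algorithm, which originates in~\cite{KVV}, orders the nodes uniformly at random and probes the pairs lexicographically. Chan, Chen, Wu and Zhao~\cite{CCWZ} showed that its ratio on arbitrary graphs is at least $2(5-\sqrt7)/9\approx0.523$. This was raised to $0.526$ by Chan, Chen and Wu~\cite{CCW}, to $0.5469$ by Derakhshan, Roghani, Saneian and Yu~\cite{DRSY}, and to $0.560$ by Derakhshan and Yu~\cite{DY}. To our knowledge, $0.560$ is also the best ratio previously proved for any algorithm in this model.

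\subsection{Our Contribution and Techniques}

\begin{theorem}\label{th:main}
On every graph, the expected size of the matching found by \ranking\ is at least $0.62$ times the size of a maximum fractional matching. In particular, \ranking\ has performance ratio at least $0.62$ on arbitrary graphs.
\end{theorem}

On a triangle, \ranking\ finds one edge and the fractional optimum is $3/2$. The best constant in the first statement therefore lies between $0.62$ and $2/3$. We have not been able to decide whether it equals $2/3$, and the exact performance ratio also remains open.

The proof gives each node a \emph{loss}, so that the losses add up to the number of unmatched nodes. We show that the two ends $u,v$ of any edge have expected total loss at most $0.76$. To do so, we fix the ranks of all other nodes and vary the ranks of both $u$ and $v$.

\medskip\noindent\textbf{(1) Shifting Ranks along an Alternating Path.}
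The bad event is that $v$ is matched when $u$ is absent but unmatched when $u$ is present. It requires an alternating path from $u$ to $v$. If this path has more than two edges, we permute the ranks of every second node on it cyclically. The result is a good configuration, in which $v$ is matched, and we can recover the original from it. Moreover, the new rank of $v$ is confined to an interval on which the partner of $u$ does not change. This keeps the charge on good configurations small. Paths with two edges close a triangle and need a separate averaging argument.

\medskip\noindent\textbf{(2) Reducing to One Parameter.}
After these steps the loss is controlled by two thresholds for each of $u$ and $v$. We eliminate all but one of them and check the remaining inequalities directly.

Section~\ref{sec:pre} sets up the notation. Section~\ref{sec:events} relates bad and good events, and Section~\ref{sec:opt} evaluates the resulting bound. Appendix~\ref{sec:limits} describes the limits of the method.

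\subsection{Related Work}

\noindent\textbf{On Bipartite Graphs.}
Here the ratio of \ranking\ is at least $0.696$~\cite{MY} and at most $0.727$~\cite{KMT}. Peng and Tang~\cite{PT} obtained $0.698$ with a weighted generalization of the algorithm. Our losses are a form of the gain sharing of Devanur, Jain and Kleinberg~\cite{DJK}. Sharing according to both ranks, and integrating over the square of the two ranks, follows Huang, Tang, Wu and Zhang~\cite{HTWZ}.

\medskip\noindent\textbf{On Arbitrary Graphs.}
Aronson, Dyer, Frieze and Suen~\cite{ADFS} were the first to beat $0.5$, using a different algorithm. Two later ideas address the bad event above. In~\cite{HKT,TWZ}, the unmatched node is called a \emph{victim} and is compensated by the nodes responsible. In~\cite{DRSY} it is shown that a node with a \emph{backup} partner cannot be a victim, and that the partner of a node with no backup can be demoted without changing the matching. Derakhshan and Yu~\cite{DY} combine the two ideas; besides $0.560$, they obtain $0.615$ for graphs of odd girth at least $129$. We use both facts about backups from~\cite{DRSY}, and reprove them in our notation as Lemmas~\ref{lem:backup}(b) and~\ref{lem:fragile}. We use no compensation between nodes.

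\section{Preliminaries}\label{sec:pre}

Each node $z$ draws an independent uniform \emph{rank} $\rho(z)\in(0,1)$, and lower ranks are probed first. We ignore events of probability zero and write $t_+=\max\{t,0\}$. For an induced subgraph $K$, let $M(K)$ be the output of \ranking\ on $K$. The \emph{level} of a node in a matching is the rank of its partner, or $1$ if it is unmatched. We write $\ell_K(z)$ for the level in $M(K)$. An edge \emph{blocks} a matching if the level of each end exceeds the rank of the other end. A matching with no blocking edge is \emph{stable}.

\begin{fact}[\ranking\ is Stable]\label{fact:stable}
$M(K)$ is the unique stable matching of $K$. In particular, deleting both ends of an edge of $M(K)$ leaves the rest of the matching unchanged.
\end{fact}

Indeed, the first edge chosen joins the lowest-ranked non-isolated node to its lowest-ranked neighbor. It lies in every stable matching, and once it is present no edge touching it blocks. Now delete its ends and use induction.

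For $u\notin K$, an \emph{offer} to $u$ at $x$ in $K$ is a neighbor $z\in K$ of $u$ with $\ell_K(z)>x$. The \emph{best} offer is the one of lowest rank.

\begin{lemma}[Inserting One Node]\label{lem:path}
Insert $u$ into $K$ with rank $x$. If $u$ has no offer at $x$, the matching is unchanged. Otherwise $M(K)\oplus M(K+u)$ is an alternating path $u=u_0,u_1,u_2,\dots$, where $u_1$ is the best offer and $\rho(u_i)<\rho(u_{i+2})$ for all $i$.
\end{lemma}

Thus the level of an \emph{odd} node $u_{2i+1}$ drops from $\rho(u_{2i+2})$ to $\rho(u_{2i})$. The level of an \emph{even} node $u_{2i}$, $i\ge1$, rises from $\rho(u_{2i-1})$ to $\rho(u_{2i+1})$. A rank beyond the end of the path is read as $1$.

\begin{proof}
By Fact~\ref{fact:stable}, $u$ stays unmatched exactly when it has no offer. That the difference is a path starting at $u$ is~\cite[Lemma 2.1]{CCWZ}, and the inequality $\rho(u_i)<\rho(u_{i+2})$ is part of the Alternating Path Lemma of~\cite{DRSY}. It follows that $u_1$ is an offer. An offer of lower rank would not be an odd node, so its level would not drop, and its edge to $u$ would block $M(K+u)$.
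\end{proof}

From now on we fix an edge $\{u,v\}$, and put $G_0=G-u-v$ and $\ell_0=\ell_{G_0}$. Everything stated for $u$ also applies with $u$ and $v$ exchanged.

\begin{definition}[$\theta_u$, $w_u$, $\beta_u$]
Let $\theta_u$ be the largest level of a neighbor of $u$ in $G_0$, and let $w_u$ be a neighbor attaining it. Let $\beta_u$ be the minimum of $\theta_u$ and the largest level of a neighbor of $u$ in $G_0-w_u$. An empty maximum is $0$. A rank $x$ is \emph{safe} for $u$ if $x<\beta_u$, and \emph{fragile} if $\beta_u<x<\theta_u$.
\end{definition}

\begin{definition}[$a$, $c$, $\Theta$, $m$]
For $x<\theta_u$, let $a(x)$ and $c(x)$ be the rank and the level of the best offer to $u$ at $x$ in $G_0$. With $\rho(u)=x$, let $\Theta(x)$ be the largest level in $G_0+u$ of a neighbor of $v$ other than $u$. Put $m(x)=\max\{\beta_v,\min\{x,\theta_v\}\}$.
\end{definition}

\begin{lemma}[Backups]\label{lem:backup}\leavevmode
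\begin{enumerate}
\item[(a)] A rank $x$ is fragile for $u$ if and only if $u$ has an offer $w$ at $x$ in $G_0$ and has none in $G_0-w$. In that case $w=w_u$ is its only offer.
\item[(b)] For every $x<\theta_u$ we have $\Theta(x)\ge m(x)$.
\item[(c)] If $x$ is fragile for $u$ and $w_u\ne w_v$, then $\Theta(x)\ge\min\{\theta_u,\theta_v\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to show that deleting one offer $w$ preserves the others. Apply Lemma~\ref{lem:path} to the insertion of $w$ into $G_0-w$. A node has a lower level in $G_0-w$ than in $G_0$ only if it is even. That level is then at least $\ell_0(w)>x$.

(b) When $u$ is inserted, no level drops to less than $x$, so $\Theta(x)\ge\min\{x,\theta_v\}$. It remains to show that every $y\in(\Theta(x),\theta_v)$ is fragile for $v$. Each offer to $v$ at $y$ in $G_0$ is an odd node whose level drops past $y$. There is only one such node, say $w=u_{2k+1}$.

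Form a matching of $G_0-w$ by following $M(G_0)$ on $u_1,\dots,u_{2k}$ and $M(G_0+u)$ elsewhere. Both of these matchings are stable, so a blocking edge would have to join an odd node before $w$ to an even node after $w$. The former has level below $y$ and the latter has rank above $y$, so no edge blocks. The matching is therefore $M(G_0-w)$. It gives $v$ no offer at $y$, and (a) applies.

(c) Here $u_1=w_u$, and every later odd node keeps a level of at least $\rho(u_2)=\theta_u$.
\end{proof}

\section{Relating Bad and Good Events to Bound the Loss}\label{sec:events}

The \emph{loss} of a node $z$ is $\lambda(z)=\frac12(\ell_G(z)-\rho(z))$ if $z$ is matched in $M(G)$, and $\lambda(z)=1$ otherwise. The losses of two partners cancel. Our goal is
\begin{equation}\label{eq:goal}
\E[\lambda(u)+\lambda(v)]\le0.76.
\end{equation}
We use the notation
\[
X=1-x,\qquad \gamma(y)=\frac{1+y}2,\qquad \eta(x)=\frac{1-x^2}4 .
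\]

\subsection{Splitting the Loss into Rows}

For $x,a,T\in[0,1]$, define
\[
\varphi(y)=\begin{cases}
1+\frac12(a-x),& y>T,\\
\frac12(a-x+1-y),& x<y<T,\\
\frac12(a-x+1-y)_+,& y<\min\{x,T\}.
\end{cases}
\]
Let $f(x,a,T)=\int_a^1\varphi(y)\,dy$ and $f^\circ(x,a,T)=\int_{\max\{a,x\}}^1\varphi(y)\,dy$. Both are nonincreasing in $T$. Since $\varphi(y)\ge0$ for $y<x$, we have $f^\circ\le f$.

For $x<\theta_u$, the \emph{cost of row $x$ of $u$} is $f^\circ(x,a(x),\Theta(x))$ if the best offer to $u$ at $x$ is adjacent to $v$, and $f(x,a(x),\Theta(x))$ otherwise.

\begin{lemma}[Rows]\label{lem:rows}
Given the ranks in $G_0$, the expectation of $\lambda(u)+\lambda(v)$ is at most the integral of the row costs of $u$ over $(0,\theta_u)$ plus that of the row costs of $v$ over $(0,\theta_v)$.
\end{lemma}

\begin{proof}
Let $\rho(u)=x$ and $\rho(v)=y$. Say that $u$ \emph{leads} if $x<\theta_u$ and $a(x)<y$, and similarly for $v$. If neither leads, then $M(G_0)$ together with $\{u,v\}$ is stable, and the two losses cancel.

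Otherwise, by symmetry, assume that $u$ leads and that either $x<y$ or $v$ does not lead. We claim that the partner of $u$ in $G$ has rank $a(x)$. If $x<y$, insert $v$ into $G_0+u$. Even nodes have rank above $y$ and odd nodes start with level above $y$, so $u$ is not on the path. If $x>y$ and $v$ does not lead, insert $v$ into $G_0$ first. Its path contains no node of rank below $y$, so the best offer to $u$ is unchanged. This proves the claim.

Hence $\lambda(u)=\frac12(a(x)-x)$. If $y<\Theta(x)$, then $v$ has an offer in $G_0+u$, so it is matched and $\lambda(v)\le\frac12(1-y)$. In all cases $\lambda(u)+\lambda(v)\le\varphi(y)$. If $v$ also leads, then it has the larger rank, so its own row contributes a nonnegative term at this point.

Finally, suppose that $u$ leads, $y<x$, and the best offer to $u$ is adjacent to $v$. This node is also an offer to $v$ at $y$, so $v$ leads. The point $(x,y)$ is then covered by the row of $v$, which justifies the use of $f^\circ$.
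\end{proof}

We compare $f$ with the following function, which is decreasing in $T$:
\[
F(x,T)=\begin{cases}
(1-T)\bigl(1+\frac12(T-x)\bigr),&T\le x,\\
X-\int_x^T\gamma(y)\,dy,&T\ge x.
\end{cases}
\]
For $T\ge x$, integration gives
\begin{equation}\label{eq:slack}
f(x,a,T)=F(x,\max\{a,T\})-\kappa(a),\qquad
\kappa(a)=\tfrac14(a-x)^2-\tfrac14(x-a-X)_+^2\ge0.
\end{equation}
For $a<T<x$, it gives $F(x,T)-f(x,a,T)=\frac12\int_0^{T-a}\bigl(1-T-(X-d)_+\bigr)\,dd\ge0$. For $a\ge T$, we have $f(x,a,T)=f(x,a,a)$. So in all cases
\begin{equation}\label{eq:fF}
f(x,a,T)\le F(x,\max\{a,T\}).
\end{equation}

In the rest of this section $x$ is fixed, and expectations are over the ranks in $G_0$.

\subsection{Fragile Ranks: Demoting the Only Offer}

Define the largest tail average
\[
S(x,T)=\sup_{0\le a_0<1}\frac1{1-a_0}\int_{a_0}^1f(x,a,T)\,da,
\]
and define $S^\circ\le S$ in the same way from $f^\circ$. Both are nonincreasing in $T$.

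\begin{lemma}[Fragile Rows]\label{lem:fragile}
On the event that $x$ is fragile for $u$, the expected cost of row $x$ does not decrease if we replace it by $S^\circ(x,\Theta(x))$ when $w_u$ is adjacent to $v$, and by $S(x,\Theta(x))$ otherwise.
\end{lemma}

\begin{proof}
Condition on $w_u=w$ and on the ranks in $G_0-w$, where $u$ has no offer at $x$. By Lemma~\ref{lem:backup}(a), the event says that $M(G_0-w)$ together with $\{u,w\}$ is stable. This holds exactly when $\rho(w)>a_0$, where $a_0$ is the largest level in $G_0-w$ of a neighbor of $w$ with rank below $x$. So $a(x)=\rho(w)$ is uniform on $(a_0,1)$, while $\Theta(x)$ does not depend on $\rho(w)$.
\end{proof}

\subsection{Safe Ranks: Shifting along a Long Path}

Put $\tau=\max\{a(x),\Theta(x)\}$. When $\rho(u)=x$, the node $v$ is matched in $G$ exactly when $\rho(v)<\tau$. The bad ranks of $v$ therefore form the interval $(\tau,\theta_v)$. Let $u_1$ be the best offer to $u$ at $x$, and define
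\[
L=(\theta_v-\tau)_+\cdot\one[u_1\ne w_v],\qquad
P=(c(x)-x)\cdot\one[c(x)\le\Theta(x)].
\]

\begin{lemma}[Cyclic Shift]\label{lem:shift}
$\E\bigl[L\cdot\one[x<\beta_u]\bigr]\le\E\bigl[P\cdot\one[x<\beta_u]\bigr]$.
\end{lemma}

\begin{proof}
Consider rank vectors on $G$ in which $\rho(u)=x$ is safe for $u$. Call such a vector \emph{bad} if $u_1\neq w_v$ and $\tau<\rho(v)<\theta_v$, and \emph{good} if $x<\rho(v)<c(x)\le\Theta(x)$. The two sides of the lemma are the probabilities of these events. We construct an injection from bad vectors to good vectors that permutes the ranks of the nodes other than $u$. The permutation depends only on the relative order of the ranks, so the map preserves measure.

Take a bad vector, and put $y=\rho(v)$ and $K=G_0+u$. When $u$ is inserted, the level of $w_v$ drops past $y$. Hence $w_v=u_{2k+1}$ for some $k\ge1$. Write $t_i=\rho(u_{2i})$ for $1\le i\le k$, and $t_{k+1}=y$. Then $x<t_1<\dots<t_{k+1}$. Define new ranks by
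\[
\rho'(u_{2i})=t_{i+1}\quad(1\le i\le k),\qquad \rho'(v)=t_1,
\]
and keep all other ranks. Let $\ell'$ denote the levels of the old matching $M(K)$ under $\rho'$. The only levels that change are those of $u_{2i+1}$ for $1\le i\le k$. They rise from $t_i$ to $t_{i+1}\le\ell_0(u_{2i+1})$. Consequently, $\ell'(z)>\ell_0(z)$ only for even nodes $z$.

\smallskip\noindent\emph{The matching $M(K)$ is still stable.}
Ranks in $K$ have only increased. So a blocking edge must have the form $\{o,z\}$, where $o=u_{2i+1}$ and $1\le i\le k$. We have $z\ne u$, because $\ell'(u)=\rho(u_1)<\rho(o)$. Since $\rho(z)\le\rho'(z)<\ell'(o)\le\ell_0(o)$, stability of $M(G_0)$ under the old ranks gives
\[
\ell_0(z)<\rho(o)<\ell'(z).
\]
Thus $z$ is even. But then $\ell_0(z)$ and $\ell'(z)$ are the ranks of consecutive odd nodes, and $\rho(o)$ cannot lie strictly between them.

\smallskip\noindent\emph{The new vector is good.}
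By Lemma~\ref{lem:backup}(a) and Fact~\ref{fact:stable}, $x$ is safe exactly when a neighbor of $u$ other than $u_1$ has level above $x$ in $K$. Levels have only increased, so $x$ is still safe. The new value of $\Theta(x)$ is $y$, and it is attained only by $u_{2k+1}$.

The new value $c'$ of $c(x)$ is the rank of the best offer to $u_1$ at $\rho(u_1)$ in $G_0-u_1$, where the levels are given by $\ell'$. The node $u_2$ is such an offer, so $c'\le t_2\le y$. A neighbor $z$ of $u_1$ in $G_0$ with new rank below $t_1$ has kept its rank and is not even. As $\ell_0(u_1)=t_1$, it satisfies $\ell'(z)\le\ell_0(z)<\rho(u_1)$ and is not an offer. Hence $x<\rho'(v)<c'\le y$, as required.

\smallskip\noindent\emph{Injectivity.}
From the new vector we read off $t_1=\rho'(v)$, the matching $M(K)$, the node $u_{2k+1}$ attaining $\Theta(x)$, and its partner $u_{2k}$. We now walk backwards. Suppose that $u_{2i+1}$ and $u_{2i}$ are known, and consider the neighbors of $u_{2i}$ in $K$ whose new rank is below $\rho(u_{2i+1})$. By stability, their old levels in $K$ were all below $t_i$.

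If $i=1$, none of these levels has changed, so all are below $t_1$. If $i\ge2$, the largest of their new levels is $t_i>t_1$, and it belongs to $u_{2i-1}$. So we can tell whether $i=1$, and otherwise we find $u_{2i-1}$ and its partner $u_{2i-2}$. This recovers all shifted nodes, and hence the old ranks.
\end{proof}

\subsection{Safe Ranks: Averaging over Triangles}

Lemma~\ref{lem:shift} says nothing about bad ranks when $u_1=w_v$. The weight $\eta=\eta(x)$ is chosen so that this case obeys the same bound on average. Define
\[
\psi(T)=F(x,T)+\eta\,(\min\{T,\theta_u\}-x)_+-\eta\,(\theta_v-T)_+ .
\]
Since $\gamma(T)\ge2\eta$ for $T\ge x$, the function $\psi$ is nonincreasing on $[m(x),1]$.

\begin{lemma}[Safe Rows]\label{lem:safe}
On the event that $x$ is safe for $u$, the expected cost of row $x$ does not decrease if we replace it by $\psi(m(x))$.
\end{lemma}

\begin{proof}
By~\eqref{eq:fF} and Lemma~\ref{lem:shift}, we may first replace the cost by $R=F(x,\tau)+\eta(P-L)$. Call the row \emph{triangular} if $u_1=w_v$ and $m(x)<\theta_v$. Lemma~\ref{lem:backup}(b) gives $\tau\ge m(x)$. So a row that is not triangular has $L=(\theta_v-\tau)_+$, and
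\begin{equation}\label{eq:nontri}
R\le\psi(\tau)\le\psi(m(x)).
\end{equation}

\noindent\emph{Grouping the triangular rows.}
Take ranks for which the row is safe and triangular, and put $w=w_v$, $m=m(x)$ and $G_1=G_0-w$. Let $b$ be the rank of the best offer to $u$ at $x$ in $G_1$, which exists because $x$ is safe. Keep the ranks in $G_1$ and vary $s=\rho(w)$. The level $\theta(s)$ of $w$ in $G_0$ is nondecreasing in $s$, by Lemma~\ref{lem:path}. So the values with $\theta(s)>m$ form an interval $(s_0,1)$, and $s_0<b$.

Throughout this interval, Lemma~\ref{lem:backup}(a) gives $w_v=w$, $\theta_v=\theta(s)\le\theta_u$ and $m(x)=m$. In particular, the groups of rank vectors obtained in this way are disjoint. We show that $x$ is safe on the whole group and that $R-\psi(m)$ has nonpositive average on it. Put
\[
\theta^*=\lim_{s\uparrow b}\theta(s),\qquad
N=F(x,\theta^*)+\eta(\theta^*-x),\qquad
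\psi^*=F(x,m)+\eta(2m-x-\theta^*).
\]

If $s<b$, then $M(G_0+u)$ is $M(G_1)$ together with $\{u,w\}$. So $x$ is safe, $\Theta(x)=m$, and $P=L=0$. As $\theta(s)\le\theta^*$, we get $R-\psi(m)\le F(x,\max\{m,s\})-\psi^*$.

If $s>b$, insert $u$ into $G_1$ first. Every neighbor of $w$ in $G_1$ with rank below $\theta^*$ has level below $b$. The insertion raises only levels that are already at least $b$, and it gives $u$ level $b$. Hence $w$, inserted next, gets level at least $\theta^*$ and is not matched to $u$. So $u$ has two offers in $G_0$, the row is safe and not triangular, and $\tau\ge\theta^*$. By~\eqref{eq:nontri}, $R-\psi(m)\le\psi(\theta^*)-\psi(m)=N-\psi^*$.

In both cases $R-\psi(m)\le\max\{F(x,\max\{m,s\}),N\}-\psi^*$. This bound is nonincreasing in $s$, so it suffices to prove
\begin{equation}\label{eq:tri}
\int_0^1\max\{F(x,\max\{m,s\}),N\}\,ds\le\psi^*.
\end{equation}

\noindent\emph{Proof of~\eqref{eq:tri}.}
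Put $d=\theta^*-x$, and choose $\zeta\in[x,\theta^*]$ with $\int_\zeta^{\theta^*}\gamma=\eta d$. Then $F(x,\zeta)=N$. If $\zeta\le m$, the left side of~\eqref{eq:tri} equals $N$, and $N\le\psi^*$ because $\gamma\ge2\eta$ on $[x,1]$. Otherwise the left side equals $F(x,m)-\int_m^\zeta(1-y)\gamma(y)\,dy$. Since $(1-y)\gamma(y)\le2\eta$ on $[x,m]$, it is enough to show that
\begin{equation}\label{eq:tri2}
\int_x^\zeta(1-y)\gamma(y)\,dy\ge\eta d.
\end{equation}
The same integral over $[x,\theta^*]$ equals $d\,(2\eta-xd/2-d^2/6)$. We have $\theta^*-\zeta\le\eta d/\gamma(x)=Xd/2$. As $\gamma$ is increasing, the integral over $[\zeta,\theta^*]$ is at most
\[
\eta d\Bigl(1-\frac{\zeta+\theta^*}2\Bigr)\le\eta d\Bigl(X-d+\frac{Xd}4\Bigr).
\]
So~\eqref{eq:tri2} follows from $\eta\,(x+d-Xd/4)-xd/2-d^2/6\ge0$. This expression is concave in $d\in[0,X]$ and nonnegative at $d=0$. At $d=X$ it equals $X^2\bigl(\frac1{12}-\frac{1-x^2}{16}\bigr)\ge0$.
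\end{proof}

\subsection{Combining the Row Bounds}

Let $B_u(x)$ be the replacement for the cost of row $x$ of $u$ given by Lemma~\ref{lem:fragile} or Lemma~\ref{lem:safe}. Together with Lemma~\ref{lem:rows}, these lemmas give
\begin{equation}\label{eq:W}
\E[\lambda(u)+\lambda(v)]\le\E[W],\qquad\text{where}\quad
W=\int_0^{\theta_u}B_u(x)\,dx+\int_0^{\theta_v}B_v(x)\,dx .
\end{equation}

\section{Analyzing $W$ via a One-Parameter Relaxation}\label{sec:opt}

We show that $W\le0.76$ for every choice of ranks in $G_0$.

\subsection{Bounds on the Tail Averages}

Define
\[
J(T)=\int_T^1(1-y)\gamma(y)\,dy=\frac{(1-T)^2}2-\frac{(1-T)^3}6,\qquad
\sigma(T)=\min\Bigl\{J(T)+\frac1{48},\ \frac32J(T)\Bigr\}.
\]
Let $\omega(q)=\frac13-\frac{q^2}4-\frac{q^3}{15}$ for $q\le0.7$, and $\omega(q)=\omega(0.7)$ for $q>0.7$.

\begin{lemma}[Tail Averages]\label{lem:tails}\leavevmode
\begin{enumerate}
\item[(a)] $S(x,T)\le F(x,T)-\sigma(T)$ whenever $x\le T$.
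\item[(b)] $S(1,q)\le\omega(q)$, and $S(t,q)$ is convex in $t\in[q,1]$.
\item[(c)] $S^\circ(x,x)\le0.7-\frac23x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $\sigma=\sigma(T)$. By~\eqref{eq:slack}, $F(x,T)-f(x,a,T)=\int_T^{\max\{a,T\}}\gamma+\kappa(a)$. Truncate this function of $a$ at height $\sigma$ on $[0,x]$. The result is at most $\sigma$ on $[0,x]$ and nondecreasing on $[x,1]$. So if its integral is at least $\sigma$, then all its tail averages are at least $\sigma$. Its integral is $J(T)+I(\sigma)$, where
\[
I(\sigma)=\frac{X^3}{12}+\int_0^x\min\{\kappa(a),\sigma\}\,da .
\]
We therefore need $I(\sigma)\ge\sigma-J(T)=\min\{\frac1{48},\frac\sigma3\}$.

If $X\le\frac15$, then $\kappa(a)\ge\frac34X^2\ge\sigma$ for $a\le1-3X$, so $I(\sigma)\ge\frac25\sigma$. For $X\ge\frac15$ we show $I(\frac1{16})\ge\frac1{48}$, which suffices because $I$ is nonnegative, nondecreasing and concave. If $X\ge\frac12$, then $I(\frac1{16})=(X^3+x^3)/12\ge\frac1{48}$. If $\frac15\le X\le\frac12$, then
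\[
I\bigl(\tfrac1{16}\bigr)\ge\frac{X^3}{12}+\frac x{16}-\int_{-\infty}^x\bigl(\tfrac1{16}-\kappa(a)\bigr)_+da
=\frac1{48}+\frac{(2X-1)^2(20X^2+20X-3)}{768X}\ge\frac1{48}.
\]

(b) Each $f(t,a,q)$ is convex in $t\ge q$, so $S(t,q)$ is too. Since $S(1,q)$ is nonincreasing, we may assume $q\le0.7$. The function $f(1,a,q)=\frac12(1+a)(1-\max\{a,q\})$ has integral $\omega(q)-q^3/60$. It decreases on $[q,1]$, so only $a_0\le q$ matters. On $[0,q]$ it is linear, with slope and initial value both $\frac{1-q}2$. Hence
\[
\int_{a_0}^1\bigl(f(1,a,q)-\omega(q)\bigr)da
\le\frac{\bigl(\omega(q)-\frac{1-q}2\bigr)_+^2}{1-q}-\frac{q^3}{60}
\le\frac{q^4}{144(1-q)}-\frac{q^3}{60}\le0 .
\]
The middle step uses $\omega(q)-\frac{1-q}2\le\frac{q^2}{12}$, which is equivalent to $15q-10q^2-2q^3\le5$. The maximum of this cubic on $[0,1]$ is below $4.99$.

(c) Put $\mu=0.7-\frac23x=\frac23X+\frac1{30}$. As a function of $a$, $f^\circ(x,a,x)$ rises with slope $X/2$ to the value $X$ at $a=x$, and then decreases. We may assume $X>\mu$ and $a_0\le x$. Using $X-\mu\le X/3$, we get
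\[
\int_{a_0}^1\bigl(f^\circ(x,a,x)-\mu\bigr)da
\le\frac{(X-\mu)^2}X+\frac{X^2}2+\frac{X^3}{12}-\mu X
\le\frac{15X^3-30X^2+14X-2}{180}.
\]
The maximum of the last numerator on $[0,1]$ is below $-0.09$.
\end{proof}

\subsection{Reduction to One Parameter}

For $q\in[0,1]$, define
\begin{align*}
A(q)&=2\int_0^q\bigl(F(x,q)+\eta(x)(q-x)\bigr)dx=2q-\frac{5q^2}4-\frac{q^3}3-\frac{q^4}{24},\\
H(q)&=\int_0^q\eta(x)\,dx=\frac q4-\frac{q^3}{12}.
\end{align*}
The term $A(q)$ will be the basic cost of the rows below $q$. With $e(t)=t^2/2+t^3/6$ and
\[
\phi_0(t)=e(t)-\eta(t)(q-t)+\tfrac1{45},\qquad
\phi_1(t)=e(t)+\eta(t)(1-2q+t)-\sigma(q),
\]
the corrections for fragile ranks below $q$ will be
\[
Z_0(q)=\int_0^q\phi_0(t)_+\,dt,\qquad Z_1(q)=\int_0^q\phi_1(t)_+\,dt,\qquad
Z_2(q)=\frac{(e(q)-\sigma(q))_+^2}{5.2\,q}.
\]
The ranks above $q$ will contribute $C(q)=\frac32\bigl(0.7-\frac23q-H(q)\bigr)_+^2$ or
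\begin{align*}
U(q,\chi)=\frac{1-q}2\Bigl[&\max\bigl\{1-\tfrac32q-\tfrac12q^2+\chi,\ 1-q-\sigma(q)-H(q),\ 0\bigr\}\\
&+\max\bigl\{\tfrac12-q-\tfrac12q^2+\chi,\ \omega(q)-H(q),\ 0\bigr\}\Bigr].
\end{align*}

\begin{lemma}[One Parameter]\label{lem:reduce}
For every choice of ranks in $G_0$, the value $W$ is at most one of the following, for some $q$ in the stated range:
\begin{align*}
\Phi_1(q)&=A(q)+Z_1(q)+C(q),&&0\le q\le1,\\
\Phi_2(q)&=A(q)+Z_0(q)+U(q,0),&&0\le q\le0.44,\\
\Phi_3(q)&=A(q)+Z_1(q)+Z_2(q)+U\bigl(q,\ 0.16q+q^3/4\bigr),&&0.44\le q\le1.
\end{align*}
\end{lemma}

\begin{proof}
We are in the \emph{shared} case if $w_u=w_v$ and $\max\{\beta_u,\beta_v\}<\theta_u=\theta_v$. There we put $q=\max\{\beta_u,\beta_v\}$. Otherwise we put $q=\min\{\theta_u,\theta_v\}$. For $z\in\{u,v\}$, let $p_z=\min\{\beta_z,q\}$ and $r_z=\max\{\beta_z,q\}$.

Every fragile rank $x$ of $u$ has $\Theta(x)\ge r_v$. If $w_u\ne w_v$, this follows from Lemma~\ref{lem:backup}(b,c). If $w_u=w_v$, then either $\beta_v=q$ or $q<x<\theta_v$, and Lemma~\ref{lem:backup}(b) suffices.

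\smallskip\noindent\emph{Rows below $q$.}
Put $h(x,y)=\gamma(y)-2\eta(x)=(y+x^2)/2$, so that $\int_0^th(x,t)\,dx=e(t)$. Note that $\beta_v>q$ implies $\theta_u=q$. For $x<q$, the definition of $\psi$ and Lemma~\ref{lem:tails}(a) give
\begin{equation}\label{eq:low}
B_u(x)\le F(x,q)+\eta(x)(q-x)-\int_q^{r_v}\gamma(y)\,dy-\eta(x)(\theta_v-r_v)+\Delta_u(x),
\end{equation}
where
\[
\Delta_u(x)=\begin{cases}
\int_{\max\{x,p_v\}}^qh(x,y)\,dy,&x<p_u,\\[2pt]
D_u(x)-\eta(x)(q-x),&x>p_u,
\end{cases}
\qquad D_u(x)=\eta(x)(\theta_v-r_v)-\sigma(r_v).
\]
Integrate~\eqref{eq:low} over $x<q$, for both nodes. The first two terms give $A(q)$. We treat the next two as a credit to the ranks $t>q$ of the other node: $q\gamma(t)$ for a safe rank, and $H(q)$ for a fragile rank.

Let $p_1\le p_2$ be the values $p_u,p_v$ in order, and let $\Lambda=\int_{p_2}^q\int_t^qh(t,y)\,dy\,dt$. Neither node has a safe row in $(p_2,q)$. So the terms involving $h$ add up to at most $\int_{p_1}^qe+\int_{p_2}^qe-2\Lambda$.

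For one of the two nodes, $D=-\sigma(q)$ on all its fragile rows below $q$; in the shared case this holds because one node has no such rows. Suppose that $\delta(t)\ge-\sigma(q)$ is an upper bound on $D(t)$ for the other node. Assigning $\delta$ to the longer interval, the total of the terms $\Delta$ is at most
\begin{equation}\label{eq:excess}
\int_{p_1}^q\bigl(e(t)-\eta(t)(q-t)+\delta(t)\bigr)dt+\int_{p_2}^q\phi_2(t)\,dt,
\end{equation}
where
\begin{align*}
\phi_2(t)&=e(t)-\eta(t)(q-t)-\sigma(q)-2\int_t^qh(t,y)\,dy\\
&=e(q)-\sigma(q)-(q-t)\Bigl[\frac14+q+t+\frac{q^2+qt+t^2}6+\frac{3t^2}4\Bigr].
\end{align*}
The function $\phi_2$ is increasing. For $t\ge3q/4$, the square bracket is at least $\frac14+\frac74q+\frac45q^2$, which is at least both $2.6q$ and $4e(q)/q$. Hence $\phi_2(3q/4)\le0$, and the second integral in~\eqref{eq:excess} is at most $Z_2(q)$. Note that $Z_2(q)=0$ for $q\le0.44$.

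\smallskip\noindent\textbf{Case (1): the shared case.}
Here $p_2=r_u=r_v=q$. With $\delta(t)=\eta(t)(1-q)-\sigma(q)$, the expression~\eqref{eq:excess} is at most $Z_1(q)$. Each row $t>q$ of either node is fragile, its offer is a common neighbor, and $\Theta(t)\ge t$. By Lemma~\ref{lem:tails}(c), its bound minus its credit is at most $0.7-\frac23t-H(q)$. The rows above $q$ therefore contribute at most $C(q)$, and $W\le\Phi_1(q)$.

\smallskip\noindent\textbf{Case (2): otherwise.}
Assume $q=\theta_v\le\theta_u$, so that only $u$ has rows above $q$. After its credit, a safe row $t>q$ contributes $F(t,q)-q\gamma(t)=1-q-q^2/2-t/2$. A fragile row contributes at most $S(t,q)-H(q)$. Suppose we charge an extra $\chi$ to each safe row above $q$. The contribution of row $t$ is then at most
\[
\max\bigl\{1-q-q^2/2-t/2+\chi,\ S(t,q)-H(q),\ 0\bigr\}.
\]
This is convex in $t$. Its values at $t=q$ and $t=1$ are bounded by Lemma~\ref{lem:tails}(a,b), so its integral over $[q,1]$ is at most $U(q,\chi)$.

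It remains to bound $D_v(t)\le\eta(t)(1-r_u)-\sigma(r_u)$. The maximum of $\frac14(1-r)-\sigma(r)$ is attained at $r=\sqrt{2/3}$ and is below $0.0222<\frac1{45}$. For $q\le0.44$ we take $\delta=\frac1{45}$ and $\chi=0$, and obtain $W\le\Phi_2(q)$.

For $q\ge0.44$ we use $-\sigma'\le0.41$ on $[0.44,1]$. This holds because $-J'(r)=(1-r^2)/2$ and the branch $\frac32J$ of $\sigma$ is active only above $0.69$. For $t\le q$ it gives
\[
D_v(t)\le\eta(t)(1-q)-\sigma(q)+(r_u-q)\bigl(0.41-\eta(q)\bigr).
\]
Take the right side as $\delta(t)$. Its last term contributes at most $(r_u-q)\chi$ to~\eqref{eq:excess}, where $\chi=q(0.41-\eta(q))=0.16q+q^3/4$. We charge this to the safe rows in $(q,r_u)$, and obtain $W\le\Phi_3(q)$.
\end{proof}

\subsection{Lower Bound for the Performance Ratio}

\begin{lemma}[Evaluation]\label{lem:eval}
Each of $\Phi_1,\Phi_2,\Phi_3$ is less than $0.76$ on its range.
\end{lemma}

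\begin{proof}
We first show that each $\Phi_i(q)+\frac52q^2$ is convex.
\begin{itemize}
\item We have $A''\ge-5$ on $[0,1]$, and $A''\ge-3.5$ on $[0,0.44]$.
\item The functions $0.7-\frac23q-H(q)$ and $e(q)-\sigma(q)$ are convex, and $(g,q)\mapsto g_+^2/q$ is convex and nondecreasing in $g$. So $C$ and $Z_2$ are convex.
\item Each of $-\sigma$ and $\omega$ is a maximum of two polynomials. So each maximum in $U$, with either choice of $\chi$, is a maximum of polynomials $\pi(q)$. Every one of them satisfies $((1-q)\pi)''=(1-q)\pi''-2\pi'\ge0$. So $U$ is convex.
\item We have $Z_i(q)=\max_{0\le p\le q}\int_p^q\phi_i$ for $i=0,1$. For fixed $p$, the second derivative in $q$ of $\int_p^q\phi_1$ is at least $\frac14+\frac q2-\frac{q^2}4$ on the first branch of $\sigma$, and at least $\frac14(1-q)(3+5q)$ on the second. So $Z_1$ is convex. For $\int_p^q\phi_0$, the second derivative is $-\frac14+q+\frac34q^2$. So $Z_0+q^2/8$ is convex.
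\end{itemize}
It follows that, on an interval of length $d$, each $\Phi_i$ exceeds the larger of its two endpoint values by at most $5d^2/8$.

To evaluate $Z_0$ and $Z_1$, note that $\phi_i'\ge\frac14$. Hence $Z_i(q)\le\int_p^q\phi_i+2\phi_i(p)^2$ for any $p\in[0,q]$, and $Z_i(q)=0$ if $\phi_i(q)\le0$. We use $p=q/2$ for $Z_0$, and $p=\min\{q,\frac13\}$ for $Z_1$. This gives the upper bounds in Table~\ref{tab}.

\begin{table}[h]
\centering\small
\setlength{\tabcolsep}{4.5pt}
\begin{tabular}{|l|cc|cc|ccc|ccc|}
\hline
$q$&$A$&$Z_1$&$C$&$\Phi_1$&$Z_0$&$U$&$\Phi_2$&$Z_2$&$U$&$\Phi_3$\\ \hline
0   &0    &0    &.7350&.7350&.0010&.7500&.7510&&&\\
0.1 &.1872&0    &.5553&.7425&.0012&.5580&.7464&&&\\
0.2 &.3473&0    &.4015&.7488&.0023&.3840&.7336&&&\\
0.3 &.4782&.0001&.2739&.7522&.0050&.2595&.7427&&&\\
0.4 &.5776&.0028&.1721&.7525&.0102&.1605&.7483&&&\\
0.44&.6081&.0052&.1385&.7518&.0134&.1359&.7574&0    &.1432&.7565\\
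0.5 &.6433&.0104&.0954&.7491&&&&.0002&.1021&.7560\\
0.55&.6627&.0165&.0660&.7452&&&&.0019&.0771&.7582\\
0.6 &.6726&.0242&.0424&.7392&&&&.0051&.0550&.7569\\
0.65&.6729&.0336&.0243&.7308&&&&.0099&.0360&.7524\\
0.7 &.6632&.0453&.0114&.7199&&&&.0161&.0202&.7448\\
0.8 &.6123&.0790&.0002&.6915&&&&.0343&.0046&.7302\\
1   &.3750&.1796&0    &.5546&&&&.0855&0    &.6401\\ \hline
\end{tabular}
\caption{Upper bounds at the grid points. All entries are rounded upwards.}\label{tab}
\end{table}

For each pair of consecutive grid points, add $5d^2/8$ to the larger of the two values. The largest result occurs for $\Phi_3$ next to $q=0.55$, and it is below $0.7582+0.0016<0.76$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By~\eqref{eq:W} and Lemmas~\ref{lem:reduce} and~\ref{lem:eval}, inequality~\eqref{eq:goal} holds for every edge. Put $\alpha_z=\frac12(1-\E[\lambda(z)])\ge0$. Then $\sum_z\alpha_z=\E|M(G)|$, and $\alpha_u+\alpha_v\ge0.62$ for every edge $\{u,v\}$. So every fractional matching $(\xi_{uv})$ satisfies
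\[
0.62\sum_{\{u,v\}}\xi_{uv}\le\sum_{\{u,v\}}\xi_{uv}(\alpha_u+\alpha_v)\le\sum_z\alpha_z=\E|M(G)|.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADFS} J.~Aronson, M.~Dyer, A.~Frieze and S.~Suen. Randomized greedy matching II. \emph{Random Structures \& Algorithms}, 1995.
\bibitem{CCW} T-H.~H.~Chan, F.~Chen and X.~Wu. Analyzing node-weighted oblivious matching problem via continuous LP with jump discontinuity. \emph{ACM Transactions on Algorithms}, 2018.
\bibitem{CCWZ} T-H.~H.~Chan, F.~Chen, X.~Wu and Z.~Zhao. Ranking on arbitrary graphs: rematch via continuous LP with monotone and boundary condition constraints. \emph{SODA}, 2014. arXiv:1307.2696.
\bibitem{DRSY} M.~Derakhshan, M.~Roghani, M.~Saneian and T.~Yu. Improved approximation for Ranking on general graphs. \emph{SODA}, 2026. arXiv:2511.06504.
\bibitem{DY} M.~Derakhshan and T.~Yu. A unified framework for analysis of randomized greedy matching algorithms. arXiv:2604.00331, 2026.
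\bibitem{DJK} N.~R.~Devanur, K.~Jain and R.~D.~Kleinberg. Randomized primal-dual analysis of RANKING for online bipartite matching. \emph{SODA}, 2013.
\bibitem{HKT} Z.~Huang, N.~Kang, Z.~G.~Tang, X.~Wu, Y.~Zhang and X.~Zhu. Fully online matching. \emph{Journal of the ACM}, 2020.
\bibitem{HTWZ} Z.~Huang, Z.~G.~Tang, X.~Wu and Y.~Zhang. Online vertex-weighted bipartite matching: beating $1-1/e$ with random arrivals. \emph{ACM Transactions on Algorithms}, 2019.
\bibitem{KMT} C.~Karande, A.~Mehta and P.~Tripathi. Online bipartite matching with unknown distributions. \emph{STOC}, 2011.
\bibitem{KVV} R.~M.~Karp, U.~V.~Vazirani and V.~V.~Vazirani. An optimal algorithm for on-line bipartite matching. \emph{STOC}, 1990.
\bibitem{MY} M.~Mahdian and Q.~Yan. Online bipartite matching with random arrivals: an approach based on strongly factor-revealing LPs. \emph{STOC}, 2011.
\bibitem{PT} B.~Peng and Z.~G.~Tang. Harmonic Ranking for edge-weighted oblivious matching. arXiv:2608.12176, 2026.
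\bibitem{TWZ} Z.~G.~Tang, X.~Wu and Y.~Zhang. Toward a better understanding of randomized greedy matching. \emph{Journal of the ACM}, 2023.
\end{thebibliography}

\appendix
\section{Limits of the Method}\label{sec:limits}

Inequality~\eqref{eq:goal} is nearly tight for our choice of losses. Let $u$ be the center of a large star and let $v$ be a leaf. The center is matched to a leaf whose rank tends to $0$, and $v$ is unmatched with probability tending to $1$. Hence $\E[\lambda(u)+\lambda(v)]\to\frac34$, and these losses cannot certify a ratio above $5/8$ edge by edge.

Other losses may do better. However, any argument that yields a fractional vertex cover also bounds the fractional optimum, and so cannot exceed $2/3$ because of the triangle.

\end{document}
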